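\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definitions}{Definitions}

\newcommand{\intr}{\operatorname{int}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\mathcal H}
\newcommand{\BM}{H^{\mathrm{BM}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title[Weakly arc-homogeneous ENRs]{Weakly arc-homogeneous ENRs and the Modified Bing--Borsuk Conjecture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a homogeneous $3$--dimensional Euclidean neighborhood retract is a homology manifold. This follows from a strengthening of Bryant's theorem on arc-homogeneous ENRs: in dimension $n$, the isomorphisms in his hypothesis may be replaced by monomorphisms in all degrees up to $(n+3)/2$, provided that no point has trivial local homology. An example shows that monomorphisms alone do not suffice in any dimension $n\ge4$.
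\end{abstract}

\maketitle

\section{Introduction}

Bing and Borsuk \cite{BB} proved that a homogeneous Euclidean neighborhood retract of dimension at most two is a manifold. The Modified Bing--Borsuk Conjecture predicts that in dimensions $n\ge 3$ such a space is at least a homology manifold; see the surveys \cite{HR,V}. Bredon \cite{Bre} and Bryant \cite{Bry87} proved this when all local homology groups are finitely generated. For $n=3$, Krupski \cite{K} showed that the local homology is concentrated in degree $3$, but its rank remained unknown. Answering a question of Quinn \cite{Q}, Bryant \cite{Bry06} showed that homologically arc-homogeneous ENRs are homology manifolds, as are all ENRs whose local homology sheaves are locally constant. Land and Volpe \cite{LV} give a recent treatment of the locally constant case.

We show here that local constancy is needed only in degrees above $(n+3)/2$. In the other degrees the injective half of Quinn's condition is enough, and homogeneity implies that half. This proves the conjecture in dimension three. If the injective half were enough in all degrees, the whole conjecture would follow. We show that this fails for every $n\ge4$, even when all points have the same local homology. Our examples are not claimed to be homogeneous, and the conjecture remains open for $n\ge 4$.

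\section{Statement and proof of the main theorem}

\begin{theorem}\label{T-main}
Let $X$ be a connected, $n$--dimensional, weakly arc-homogeneous ENR. Assume that, for every prime field $F$, the sheaf $\HH_k(F)$ is locally constant whenever $k>(n+3)/2$. Then $X$ is a homology $n$--manifold.
\end{theorem}

The assumption on the sheaves is empty when $n\le3$.

\begin{corollary}\label{C-hom}
Let $X$ be an $n$--dimensional locally homogeneous ENR. If $H_k(X,X-x;F)$ is finite dimensional for all $k>(n+3)/2$ and all prime fields $F$, then $X$ is a homology $n$--manifold. In particular, every homogeneous $3$--dimensional ENR is a homology $3$--manifold.
\end{corollary}

Thus a compact homogeneous $3$--dimensional ENR has $H_3(X;\Z/2)\neq0$, and is never an absolute retract.

\begin{definitions}
An \emph{ENR} is a space homeomorphic to a retract of an open subset of a Euclidean space. It is a \emph{homology $n$--manifold} if $H_*(X,X-x;\Z)\cong H_*(\R^n,\R^n-0;\Z)$ for all $x$. It is \emph{locally homogeneous} if, for all $x,y\in X$, some homeomorphism between open neighborhoods of $x$ and $y$ takes $x$ to $y$. A path $\alpha\colon I\to X$, with graph $\Gamma(\alpha)$, determines a homomorphism
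\[
\alpha_\#\colon H_*(X,X-\alpha(0))\xrightarrow{\ \times0\ }H_*(X\times I,X\times I-\Gamma(\alpha)).
\]
Quinn calls $X$ \emph{homologically arc-homogeneous} if every $\alpha_\#$ is an isomorphism over $\Z$. We call $X$ \emph{weakly arc-homogeneous} if, over every prime field, every $\alpha_\#$ is injective and nonzero. (The word ``nonzero'' excludes manifolds with boundary.) We write $\HH_k(R)$, or $\HH_k$, for the sheaf with stalks $H_k(X,X-x;R)$. A sheaf has \emph{unique continuation} if a section over a connected open set that vanishes at one point vanishes identically.
\end{definitions}

We use the following standard facts about an ENR $X$ and its open subsets $U$; see \cite[Section II.17 and Chapter V]{Bre}. Here $\BM_*$ is Borel--Moore homology, and $U'\Subset U$ means that $U'$ is open with compact closure in $U$.
\begin{enumerate}
\item[(F1)] The $\HH_k$ are the homology sheaves of a complex $\mathcal D$, the dualizing complex. Its hypercohomology over $U$ in degree $-k$ is $\BM_k(U)$, and with compact supports it is $H_k(U)$. In particular, the $\HH_k$ do not all vanish on a nonempty $U$. If $\HH_k=0$ for $k>d$, then $\BM_d(U)=H^0(U;\HH_d)$.
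\item[(F2)] Over a field, $\BM_k(U)$ is the dual of $H^k_c(U)$. If $\dim X=n$, then $\BM_k(U;R)=0$ for $k>n$, and $\BM_n(U;R)=\Hom(H^n_c(U;\Z),R)$. Moreover, $H^n_c(U;\Z)\ne0$ for some $U$.
\item[(F3)] If $U'\Subset U$, the maps induced on $H_k$, $H^k$ and $H^k_c$ have finitely generated images. Over a field, the same therefore holds for $\BM_k$.
\end{enumerate}
Over a field, call a functor of $U$ \emph{tame} if the map induced by every inclusion $U'\Subset U$ has finite rank. In a natural exact sequence, a term lying between two tame terms is tame. To see this, choose $U'\Subset U''\Subset U$ and chase the resulting three rows.

Until the proof of Theorem~\ref{T-main}, coefficients lie in a prime field $F$.

\begin{lemma}\label{L-path}
All the maps $\alpha_\#$ are injective if and only if all the sheaves $\HH_k$ have unique continuation. If, in addition, every $\alpha_\#$ is onto in degree $k$, then $\HH_k$ is locally constant.
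\end{lemma}

\begin{proof}
Let $z\in H_k(X,X-U)$ and let $\alpha$ be a path in $U$. As in \cite{Bry06}, the germs of $z$ at $\alpha(0)$ and $\alpha(1)$ have the same image in $H_k(X\times I,X\times I-\Gamma(\alpha))$. If $\alpha_\#$ is injective and the second germ is zero, so is the first. Sections are locally given by such classes $z$, so injectivity implies unique continuation.

Now suppose that germs $\eta$ at $\alpha(0)$ and $\eta'$ at $\alpha(1)$ have the same image. Represent them by chains $c$ and $c'$. Choose a chain $w$ in $X\times I$ with $\partial w=c'\times1-c\times0$ modulo chains missing $\Gamma(\alpha)$. Extend $\alpha$ by constants to $\R$, and add $c\times[-1,0]$ and $c'\times[1,2]$, suitably oriented, to $w$. The boundary of the resulting chain misses the graph over $(-1,2)$. The local homology sheaf of $X\times\R$ in degree $k+1$ is the pullback of $\HH_k$, so this chain gives a continuation of $\eta$ to $\eta'$ along $\alpha$.

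Under unique continuation, $\eta'=0$ forces $\eta=0$, so $\alpha_\#$ is injective. If the maps $\alpha_\#$ are also onto in degree $k$, every germ of $\HH_k$ continues uniquely along every path. By the monodromy theorem, $\HH_k$ is then constant on each connected open set that contracts in $X$.
\end{proof}

So the hypothesis on the sheaves in Theorem~\ref{T-main} holds if the maps $\alpha_\#$ are onto in degrees above $(n+3)/2$. By universal coefficients and (F1), a connected homologically arc-homogeneous ENR satisfies all the hypotheses. Hence Theorem~\ref{T-main} contains the main theorem of \cite{Bry06}.

The next property also underlies the theorem of Bredon and Bryant on homogeneous ENRs \cite{Bre,Bry87}.

\begin{lemma}\label{L-baire}
A locally homogeneous ENR is weakly arc-homogeneous.
\end{lemma}

\begin{proof}
The local homology is nonzero at some point, hence at every point. Let $\{U_i\}$ be a countable basis. The groups $H_k(X,X-\overline U_i)$ are countable, and each of their elements defines a section over $U_i$. The frontier in $U_i$ of the support of such a section is nowhere dense. By the Baire category theorem, some point $x$ lies on none of these frontiers. Every section agrees locally with one of these, so $x$ lies on the frontier of the support of no section. By local homogeneity, the same is true of every point. This is unique continuation, and Lemma~\ref{L-path} applies.
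\end{proof}

In the next three lemmas, $V$ is a connected ENR whose sheaves $\HH_k$ have unique continuation. We assume that $\HH_k=0$ for $k>d$, and that $s\in\BM_d(V)$ is nonzero at every point. We also fix $e\le d$ such that $\HH_k$ is locally constant for $k>e$. The choice $e=d$ is always allowed. The first lemma is a weak substitute for Poincar\'e duality.

\begin{lemma}\label{L-cap}
The stalks of $\HH_k$ are finite dimensional for $k>e$. After $V$ is replaced by a smaller connected open set, the map
\[
s\frown\colon H^j(U)\to\BM_{d-j}(U),\qquad U\subseteq V\text{ open},
\]
is injective for $j\le d-e$. For $j=d-e+1$, its kernel is finite dimensional whenever $U$ has finitely many components.
\end{lemma}

\begin{proof}
A finite dimensional graded subspace $W\subseteq\BM_*(V)$ defines a morphism $\bigoplus_k W_k\otimes F_V[k]\to\mathcal D$ in the derived category. Let $\mathcal C$ be its cone, and write $C_r(U)$ for the hypercohomology of $\mathcal C$ over $U$ in degree $-r$. There is a natural exact sequence
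\begin{equation}\label{E-cone}
\cdots\to C_{r+1}(U)\to\bigoplus_kW_k\otimes H^{k-r}(U)\xrightarrow{\ \frown\ }\BM_r(U)\to C_r(U)\to\cdots,
\end{equation}
so each $C_r$ is tame.

Suppose that the homology sheaves of $\mathcal C$ vanish above degree $t$, and that the one in degree $t$, say $\mathcal Q$, has unique continuation. Then $C_r(U)=0$ for $r>t$, and $C_t(U)=H^0(U;\mathcal Q)$. If $U$ is connected and $\emptyset\ne U'\Subset U$, the restriction $C_t(U)\to C_t(U')$ is injective and has finite rank. Hence
\begin{equation}\label{E-finite}
\dim C_t(U)<\infty\quad\text{for every connected open }U.
\end{equation}

We use this by descending induction on $t$, starting with $t=d$. Suppose that $t\ge e$ and that the stalks are finite dimensional in degrees above $t$. Shrink $V$ and choose $W$, concentrated in those degrees, so that it maps isomorphically onto those stalks at every point. Then $\mathcal Q=\HH_t$. If $t>e$, this sheaf is locally constant, and \eqref{E-finite} shows that its stalks are finite dimensional. This proves the first assertion.

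If $e<d$, take the $W$ just described for $t=e$. It contains $s$. If $e=d$, take $W=Fs$ and $t=d$. Then $\mathcal Q=\HH_d/Fs$. This sheaf has unique continuation, because a section of $\HH_d$ that equals $cs$ at one point, with $c\in F$, does so on any connected domain. In either case the remaining assertions follow from \eqref{E-cone} with $r=d-j$, together with \eqref{E-finite}.
\end{proof}

\begin{lemma}\label{L-sep}
Let $A\subseteq V$ be a point or an arc, with $\dim A\le d-2$. If $U\subseteq V$ is open and connected, then $U-A$ is connected.
\end{lemma}

\begin{proof}
Since $\BM_{d-1}(U\cap A)=0$, the restriction $\BM_d(U)\to\BM_d(U-A)$ is onto. A separation of $U-A$ would therefore give a section over $U$ that equals $s$ on one part and $0$ on the other. This contradicts unique continuation.
\end{proof}

The main step is to compare the local homology at a point with the homology of the complement of an arc through that point.

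\begin{lemma}\label{L-arc}
Suppose that $d\ge2$ and that $V$ has been shrunk as in Lemma~\ref{L-cap}. Then $H_k(V,V-x)$ is finite dimensional for all $x\in V$ and all $k\le d-e+3$.
\end{lemma}

\begin{proof}
We may assume that $k\le d$. By Lemma~\ref{L-sep}, $V$ has no cut point. In a Peano continuum without cut points, every point lies on a simple closed curve \cite{Wh}. Apply this to $V$, or to its one-point compactification if $V$ is not compact. We obtain an arc $A=A_1\cup A_2$ in $V$, where $A_1$ and $A_2$ are arcs meeting only at their common endpoint $x$.

Put $j=k-2$. We claim that $U\mapsto H^j(U-A)$ is tame. The exact sequence
\[
\BM_{d-j}(U)\to\BM_{d-j}(U-A)\to\BM_{d-j-1}(U\cap A)
\]
and (F3), applied to $V$ and to $A$, show that $\BM_{d-j}(U-A)$ is tame. Let $U'\Subset U$. By enlarging $U'$, we may assume that it has finitely many components. By naturality, the composite
\[
H^j(U-A)\to H^j(U'-A)\xrightarrow{\ s\frown\ }\BM_{d-j}(U'-A)
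\]
has finite rank. If $j\le d-e$, the second map is injective. Otherwise $j=d-e+1$, so $d\ge k\ge3$. Then $U'-A$ has finitely many components by Lemma~\ref{L-sep}, and the second map has finite dimensional kernel. This proves the claim. By duality of vector spaces, $H_{k-2}(U-A)$ is tame. The exact sequence of the pair now shows that $H_{k-1}(U,U-A)$ is tame.

Let $U$ be an open neighborhood of $x$ that misses both endpoints of $A$. Consider the Mayer--Vietoris sequence
\[
\bigoplus_{i=1,2}H_k(U,U-A_i)\to H_k(U,U-x)\xrightarrow{\ \partial\ }H_{k-1}(U,U-A).
\]
A class in $H_k(U,U-A_i)$ is represented by a chain in $U$ whose boundary misses $A_i$. This chain defines a section of $\HH_k$ on a neighborhood of all of $A_i$. The section vanishes at the endpoint outside $U$, and hence at $x$. So the first map is zero and $\partial$ is injective.

If $x\in U'\Subset U$, then by excision $\partial$ factors through
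\[
H_{k-1}(U',U'-A)\to H_{k-1}(U,U-A),
\]
which has finite rank. Thus $H_k(U,U-x)$ is finite dimensional.
\end{proof}

\begin{lemma}\label{L-field}
Let $X$ be a connected weakly arc-homogeneous ENR, and let $d$ be the largest degree with $\HH_d\neq0$. If $\HH_k$ is locally constant for $k>(d+3)/2$, then $\HH_k=0$ for $k\neq d$, and $\HH_d$ is locally constant of rank one.
\end{lemma}

\begin{proof}
By unique continuation, germs that are independent at a point remain independent nearby. So each function $x\mapsto\dim H_k(X,X-x)$ is lower semicontinuous. So is their sum $b(x)$, and $b\ge1$ everywhere. It suffices to show that $b=1$ on a dense set. For then $b=1$ everywhere, a generator at $x$ remains a generator near $x$, and its degree is constant on $X$.

Take a nonempty open set. If $d\ge4$, then $\HH_d$ is locally constant, so $d$ is also the top degree on this set. If $d\le3$, replace $d$ by the top degree on this set; the hypothesis of local constancy remains empty there. Pass to a connected open subset $V$ carrying a class $s$ of degree $d$ that is nowhere zero.

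If $d=0$, then $V$ is a point and $b=1$. If $d=1$, choose an arc in $V$, and let $A$ be this arc without its endpoints. Since $\BM_2$ vanishes on open subsets of $V$, the local homology of $A$ in degree $1$ injects into that of $V$. The fundamental class of $A$ therefore gives a section with support exactly $A$. By unique continuation $A$ is open in $V$, so $b=1$ on $A$.

If $d\ge2$, put $e=\min\{d,\lfloor(d+3)/2\rfloor\}$. Then $e\le d-e+3$, so Lemmas~\ref{L-cap} and~\ref{L-arc} show that $b$ is finite on a smaller $V$. By the Baire category theorem, $b$ is bounded on some nonempty open set. It attains its maximum there on an open subset, where all the $\HH_k$ are locally constant of finite rank.

We finish with Bredon's argument \cite{Bre}. On a small connected open set $U$, we have $\mathcal D\cong\bigoplus_kW_k\otimes F_U[k]$ with $W$ finite dimensional. By (F1) and (F2),
\[
H_r(U)\cong\bigoplus_kW_k\otimes H_c^{k-r}(U),\qquad H^d_c(U)\cong W_d^*\neq0.
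\]
If $W_k\ne0$, then $H_{k-d}(U)\neq0$, so $k=d$. Now $F\cong H_0(U)\cong W_d\otimes W_d^*$, and hence $b=1$ on $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
By (F2), there are $U'\Subset U$ such that $H^n_c(U';\Z)$ has nonzero image in $H^n_c(U;\Z)$. This image is finitely generated, so it maps onto $\Z/p$ for some prime $p$. Thus $\HH_n(\Z/p)\neq0$, and Lemma~\ref{L-field} applies over $\Z/p$ with $d=n$.

An extension of locally constant sheaves with finite stalks is locally constant. The coefficient sequences $0\to\Z/p^{j-1}\to\Z/p^j\to\Z/p\to0$ therefore show inductively that $\HH_k(\Z/p^j)=0$ for $k\ne n$, and that $\HH_n(\Z/p^j)$ is locally constant and maps onto $\HH_n(\Z/p)$.

Given $x\in X$, choose connected open neighborhoods $U'\Subset U$ of $x$ with $U$ contractible in $X$. These sheaves are all constant on $U$. So a nowhere zero section of $\HH_n(\Z/p)$ over $U$ lifts to each $\HH_n(\Z/p^j)$. By (F2), the image of $H^n_c(U';\Z)$ in $H^n_c(U;\Z)$ then maps onto $\Z/p^j$ for every $j$. Being finitely generated, it maps onto $\Z$. We obtain an epimorphism
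\[
s\in\Hom(H^n_c(U';\Z),\Z)=\BM_n(U';\Z).
\]
Its reduction over any prime field $F$ is nonzero, and hence is nonzero at $x$ by unique continuation.

Lemma~\ref{L-field} now applies with $d=n$ over every $F$, and the germ of $s$ generates $H_*(X,X-x;F)$. A cycle representing this germ gives a chain map from $\Z[n]$ to the singular complex of $(X,X-x)$. Its cone is acyclic over $\mathbb Q$ and over every $\Z/p$, and so is acyclic over $\Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C-hom}]
Each component of $X$ has dimension $n$, and is weakly arc-homogeneous by Lemma~\ref{L-baire}. A sheaf with unique continuation whose stalks all have the same finite dimension is locally constant. So Theorem~\ref{T-main} applies.
\end{proof}

The argument also gives a vanishing theorem, which may be compared with Krupski's result \cite{K} in degrees at most two.

\begin{theorem}
Let $X$ be a locally homogeneous ENR whose cohomological dimension $d$ over a prime field $F$ is at least $4$. Then $H_k(X,X-x;F)=0$ for $k\le3$.
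\end{theorem}

\begin{proof}
By (F1) and (F2), $d$ is the top degree of local homology. Lemma~\ref{L-arc}, with $e=d$, shows that $\HH_k$ has finite dimensional stalks for $k\le3$. These sheaves are therefore locally constant. Suppose that the lowest nonzero sheaf $\HH_l$ has $l\le3$. For a small $U$, the corner term of the hypercohomology spectral sequence gives $H_{l-d}(U)\cong H^d_c(U;\HH_l)\ne0$. This is impossible, since $l<d$.
\end{proof}

\section{Statement and construction of the example}

\begin{theorem}\label{T-ex}
There is a compact, contractible, $4$--dimensional, weakly arc-homogeneous ENR $X\subset\R^5$ with the following property. For every $x\in X$ and every prime field $F$, the group $H_k(X,X-x;F)$ is zero if $k\neq4$, and has countably infinite dimension if $k=4$.
\end{theorem}

By Lemma~\ref{L-path}, $X\times\R^{n-4}$ is weakly arc-homogeneous for every $n\ge4$. So weak arc-homogeneity forces a connected $n$--dimensional ENR to be a homology manifold exactly when $n\le3$. It also follows that the range of degrees in Theorem~\ref{T-main} is best possible for $n=4$ and $n=5$. We do not prove that it is best possible for larger $n$.

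The space is a local version of the Lakes of Wada. Luba\'nski \cite{L} constructed an ANR that is the common boundary of three regions. We need such behavior in every ball, and we need the complement to have no higher local homology. To get both, we model the complement on open maps with finite fibers, an idea suggested by the light open maps of Walsh \cite{Wa}. We use general position and regular neighborhoods as in \cite{RS}.

\begin{definitions}
Let $M\subset\R^5$ be a compact connected PL $5$--manifold. Put $Y=\partial M$ and $P=\R^5-\intr M$; primes and subscripts on $M$ carry over to $Y$ and $P$. We call $M$ \emph{$\epsilon$--good} if the following hold for some $0<\delta\le\epsilon$.
\begin{enumerate}
\item[(G1)] Any two $3\delta$--close maps of a finite graph into $M$ are homotopic in $M$, rel any subgraph on which they agree, with tracks of diameter less than $\epsilon$.
\item[(G2)] There are finitely many pairs $(U_a,Z_a)$, where $U_a$ is open in $M$, $Z_a$ is a nonempty connected open subset of $Y$, and $U_a\cup Z_a$ has diameter less than $\delta$. The sets $U_a\cap Z_a$ cover $Y$. Each $\overline U_a$ is covered by those $U_b$ for which $Z_a\cap Z_b\ne\emptyset$.
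\end{enumerate}
We write $B(x,t)$ for an open ball in $\R^5$. The constants implicit in $O(\cdot)$ are absolute. In a space equipped with a map to $\R^5$, the \emph{size} of a subset is the diameter of its image.
\end{definitions}

\begin{lemma}\label{L-model}
Let $M$ be $\epsilon$--good and let $m\ge1$. There are a compact polyhedron $T\supseteq Y$, a PL map $\phi\colon T\to M$ that is the identity on $Y$, and a retraction $r\colon T\to Y$, such that:
\begin{enumerate}
\item $\phi$ is open, and each of its fibers is finite with at least $m$ points;
\item $r$ is $O(\epsilon)$--close to $\phi$;
\item every map of a finite graph into $T$ can be deformed into $Y$, rel any subgraph already mapped into $Y$, with tracks of size $O(\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first arrange (1) and (2). Write $S^\circ$ for the interior of $S$ relative to $M$. Choose compact polyhedra $S_b\subseteq U_b$ so large that the sets $S_b^\circ\cap Z_b$ cover $Y$, and that each $\overline U_a$ is covered by those $S_b^\circ$ with $Z_a\cap Z_b\neq\emptyset$. The union of the $S_b^\circ$ is open and closed, so it is $M$. Repeat each triple $(U_b,Z_b,S_b)$ $m$ times, and choose distinct points $z_b\in Z_b$.

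A \emph{sheet} is a PL map $g\colon S\to Y$ defined on a compact subpolyhedron of $M$. The \emph{basic} sheets are the identity of $Y$ and the constant maps $z_a\colon S_a\to Y$. Let $g\colon S\to Y$ be basic and let $x\in S$. There is an index $b$ with $x\in S_b^\circ$ such that $g(x)$ and $z_b$ lie in a connected open set $Z$. Here $Z=Z_b$ if $g$ is the identity, and $Z=Z_a\cup Z_b$ if $g=z_a$. Near $x$ the map $g$ is null-homotopic in $Z$. So there is a sheet $S_b\to Z$ that agrees with $g$ near $x$ in $S$ and equals $z_b$ near the frontier of $S_b$.

By compactness, we can add finitely many such sheets to the basic ones so as to obtain a family with the following property.
\begin{enumerate}
\item[$(*)$] For each member $g\colon S\to Y$ and each $x\in S$, there is a member $g'\colon S'\to Y$ with $x\in S'^\circ$ that agrees with $g$ on a neighborhood of $x$ in $S$.
\end{enumerate}
The new sheets need no further additions, because they agree with basic sheets near their frontiers. Every member moves points less than $2\delta$.

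Let $\kappa\colon M\to M$ be a PL map that moves points less than $\delta$, projects a thin collar $C=Y\times[0,1]$ onto $Y=Y\times0$, and is a homeomorphism from $M-C$ to $\intr M$. Replace each member $g$ by $g\kappa$, defined on $\kappa^{-1}(S)$. Property $(*)$ persists, and the identity sheet becomes the projection $C\to Y$. Let $T_0\subseteq M\times Y$ be the union of the graphs of these sheets. Identify $Y$ with its diagonal in $T_0$, and let $\phi$ and $r$ be the two projections. They are $3\delta$--close. The map $\phi$ is open by $(*)$, and its fibers are finite with at least $m$ points.

We shall need the following sections of $\phi$.
\begin{enumerate}
\item[$(**)$] Let $\alpha$ be a point of $Y$, or an arc in $M$ that meets $Y$ exactly in its initial point. Then there is a PL map $u$ from a neighborhood of $\alpha$ to $Y$ whose graph lies in $T_0$ and which fixes the points of $Y$ in its domain.
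\end{enumerate}
To prove this, continue the germ of the projection $C\to Y$ along $\alpha$, changing sheets finitely often at points where two sheets have the same germ. Let $t$ be the supremum of the times that can be reached. Since the family is finite, a single sheet $g$ is the last one used for a sequence of times tending to $t$. Apply $(*)$ to $g$ at $\alpha(t)$. We can change to $g'$ at one of those times and continue through $t$. So the continuation reaches the end of $\alpha$. As $\alpha$ is embedded, the sheets used fit together on a thin neighborhood of it.

Next we enlarge $T_0$ to obtain (3). The part of $T_0$ over $C$ is the product $\phi^{-1}(Y)\times[0,1]$. Hence $T_0$ deformation retracts, with short tracks, onto
\[
T_0'=(Y\times[0,1])\cup\phi^{-1}(\overline{M-C}).
\]
This polyhedron meets $\phi^{-1}(Y)$ only in $Y$. Triangulate it so that $Y$ is a full subcomplex and $\phi$ embeds each simplex linearly, with image of diameter less than $\epsilon$. Let $G$ be the union of the edges not contained in $Y$. Let $D$ be $G\times I$ with $v\times I$ collapsed for each $v\in G\cap Y$.

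By (G1), there is a homotopy $h\colon D\to M$ from $r|G$ to $\phi|G$ with tracks of diameter less than $\epsilon$. Put $h$ in general position, rel $G\times1$. Then it is PL, embeds $G\times0$ in $Y$, takes the rest of $D$ into $\intr M$, and embeds the disk over each edge of $G$. Attach $D$ to $T_0$ by $h$ on $G\times0$ and by the identity on $G\times1$. Extend $\phi$ over $D$ by $h$. Extend $r$ by a small homotopy in $Y$ between $h|G\times0$ and $r|G$.

It remains to restore openness. By $(**)$ and compactness, we can subdivide $G$ into arcs $J$ so short that each disk $h(J\times I)$ lies in the domain of a map $u_J$ as in $(**)$. Let $Q_J$ be a thin regular neighborhood of this disk in $M$, inside that domain. It is a ball, and its boundary meets the disk in the arc $h(J\times0)$. Attach a separate copy of each $Q_J$ to $T_0\cup D$ along
\[
E_J=\partial Q_J\cup h(J\times I).
\]
On $\partial Q_J$ use the map $x\mapsto(x,u_J(x))$, and on the disk use the inverse of $h|J\times I$. These maps agree on their common arc. Together they form a PL section of $\phi$, and hence an embedding.

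Call the resulting polyhedron $T$, and extend $\phi$ by the inclusions $Q_J\subseteq M$. Every point of $T$ lies in $T_0$ or in the interior of some $Q_J$, so (1) holds. The set $E_J$ deformation retracts onto $\partial Q_J$, where $r=u_J$. Hence $r$ extends over $Q_J$ with values in $r(E_J)\cup u_J(Q_J)$. This gives (2).

Each $E_J$ is connected, so $(Q_J,E_J)$ is $1$--connected. A graph in $T$ can therefore be pushed into $T_0\cup D$ by moves inside the balls $Q_J$. It can then be pushed into $T_0'\cup D$, and then, by cellular approximation, into $Y\cup D$. Finally, it slides along $D$ into $Y$. Each of these four moves fixes $Y$ and has size $O(\epsilon)$. This proves (3).
\end{proof}

We now remove from $M$ a neighborhood of a $2$--complex that collapses to $Y$ and imitates $T$.

\begin{lemma}\label{L-step}
Let $M$ be $\epsilon$--good and let $m\ge1$. There is a number $\lambda\in(0,\epsilon)$ such that, for every $\epsilon'>0$, some $\epsilon'$--good manifold $M'\subset\intr M$ has the following properties.
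\begin{enumerate}
\item There are a retraction $M\to M'$ and a strong deformation retraction of $P'$ onto $P$, both moving points by $O(\epsilon)$.
\item For $x\in M'$ and $j\ge1$, the inclusion $P'\cap B(x,\lambda)\to P'\cap B(x,O(\epsilon))$ is zero on $H_j$, with any coefficients.
\item For $x\in M'$, there are $m$ points of $Y'$ in different components of $P'\cap B(x,\lambda)$, each joined to $x$ by a path in $M'$ of diameter less than $\epsilon'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $T$ from Lemma~\ref{L-model}, and extend $\phi$ and $r$ by the identity to $\widehat T=P\cup_YT$. The map $\phi\colon\widehat T\to\R^5$ is proper and has finite fibers. Surround the points of each fiber over $M$ by small disjoint neighborhoods. Since $\phi\colon T\to M$ is open and $M$ is compact, there is a $\lambda\in(0,\epsilon)$ such that the following holds for every $x\in M$.
\begin{enumerate}
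\item[$(\dagger)$] The set $\phi^{-1}B(x,2\lambda)$ is a disjoint union of at least $m$ open sets. Each of them contains a point over every point of $M\cap B(x,2\lambda)$, and each is mapped by $r$ into a contractible subset of $P$ of diameter less than $\epsilon$.
\end{enumerate}

Choose $\delta'<\min\{\epsilon',\lambda\}$ so that $3\delta'$--close maps into $M$ are homotopic, rel the set where they agree, with tracks of diameter less than $\epsilon'/2$. Triangulate $T$ and $M$ so that $Y$ is a subcomplex, $\phi$ is simplicial, and the mesh $\eta$ of $M$ is much smaller than $\delta'$. Let $G$ now denote the $1$--skeleton of $T$. If $a$ is a vertex of $T$, then by openness every simplex of $M$ containing $\phi(a)$ lifts to a simplex containing $a$. In particular, edge paths lift.

We build a polyhedron $K\supseteq Y$ and a map $\psi\colon K\to T$, equal to the identity on $Y$, in three rounds. Sizes in $K$ are measured by $\phi\psi$. Use Lemma~\ref{L-model}(3) to deform $G$, rel $G\cap Y$, to a nondegenerate PL map $G\to Y$.

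In the first round, attach to $Y$ one arc for each vertex outside $Y$. In the second, attach one disk for each edge not contained in $Y$. Do this so as to form the mapping cylinder of $G\to Y$, reduced along $G\cap Y$, and define $\psi$ by the deformation. Each arc has a free end and each disk has a free side. Together with $G\cap Y$, these free faces form a copy of $G$ on which $\psi$ is the identity.

For the third round, choose finitely many interior points in each disk, so that every point of the disk is joined within it to a chosen point by a path of size less than $\eta$. For each chosen point, take a PL arc $\beta$ in the disk from a vertex of $G$ to that point. The path $\psi\beta$ is homotopic in $T$, rel its initial point and with tracks of size $O(\eta)$, to a nondegenerate PL path $\beta'$ in $G$. Attach a triangle by gluing two of its sides to $\beta$ and $\beta'$, and define $\psi$ on it by this homotopy. Its third side is free.

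This completes $K$. All the attached cells have size $O(\epsilon)$. Thanks to the triangles, every point of $K$ is joined in $K$ to a vertex of $G$ by a path of size $O(\eta)$.

For a vertex $a$ of $G$, let $K_a$ be the path component of $(\phi\psi)^{-1}B(\phi(a),c\eta)$ that contains $a$. Here $c$ is a sufficiently large absolute constant. Then $K_a$ contains the neighbors of $a$ in $G$. Moreover, every $k\in K$ lies in some $K_a$ for which $\phi\psi(k)$ has barycentric coordinate at least $1/6$ at $\phi(a)$. Indeed, join $k$ to a vertex $b$ of $G$ by a path of size $O(\eta)$. Approximate the image of this path by an edge path from $\phi(b)$ to a vertex of $M$ with the required coordinate, and lift the edge path starting at $b$.

Let $\mu>0$ be very small compared with all the preceding choices. Since $K-Y$ is $2$--dimensional and $M$ is $5$--dimensional, $\phi\psi$ is $\mu$--close to a PL embedding that fixes $Y$ and takes $K-Y$ into $\intr M$. Identify $K$ with its image. Take a triangulation of $M$ of mesh less than $\mu$ in which all the cells are subcomplexes. Let $N$ be the second derived neighborhood of $K$, and put $M'=\overline{M-N}$, so that $P'=P\cup N$. There are a retraction $\pi\colon P'\to P\cup K$ and a retraction $\rho\colon M-K\to M'$ with $\rho(N-K)=Y'$, both moving points less than $\mu$.

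\emph{Proof of (1).} The neighborhood $N$ is obtained from a thin collar of $Y$ by adding, in three rounds, one ball for each cell. The balls in a given round are disjoint and have diameter $O(\epsilon)$. Each meets the boundary of the remaining manifold in a $4$--ball, because its cell was attached along a face. Each ball therefore deformation retracts onto this $4$--ball, and retracts onto the complementary $4$--ball in its boundary. This gives (1), and shows that $M'$ is a connected PL manifold.

\emph{Proof that $M'$ is $\epsilon'$--good.} For (G1), take a homotopy in $M$ provided by the choice of $\delta'$. Push it off $K$ by general position, keeping its ends and its stationary part fixed, and apply $\rho$.

For (G2), let $a$ run over the vertices of $G$. Let $U_a$ be the intersection of $M'$ with the open star of $\phi(a)$ in the triangulation of mesh $\eta$. Let $N_a$ be the component containing $K_a$ of the open $\mu$--neighborhood of $K_a$ in $N$. The set $N_a-K$ is connected, since $K$ consists of boundary points of $N$ and a polyhedron of codimension three. Let $Z_a$ be a thin connected open neighborhood of $\rho(N_a-K)$ in $Y'$. Then $U_a\cup Z_a$ has diameter $O(\eta)<\delta'$.

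A point $y\in Y'$ lies in a simplex of $N$ that contains some $k\in K$. Choose $a$ for $k$ as above. Then $y\in N_a$, so $y\in Z_a$. Also $y\in U_a$, since $y$ is within $2\mu$ of $\phi\psi(k)$. Next, a point of $\overline U_a$ lies in a simplex of $M$ containing $\phi(a)$. Lifting this simplex shows that the point lies in some $U_b$ with $b$ equal or adjacent to $a$. Then $b\in K_a\cap K_b$. So $N_a\cap N_b$ is a nonempty open subset of $N$, and hence $Z_a\cap Z_b\neq\emptyset$.

\emph{Proof of (2) and (3).} Extend $\psi$ by the identity on $P$, and put $\theta=\psi\pi\colon P'\to\widehat T$. The map $\phi\theta$ moves points less than $2\mu$. So $\theta$ takes $P'\cap B(x,\lambda)$ into $\phi^{-1}B(x,2\lambda)$. By $(\dagger)$, the map
\[
r\theta\colon P'\cap B(x,\lambda)\to P\cap B(x,O(\epsilon))
\]
is zero on $H_j$ for $j\ge1$. If $f_t$ is the deformation in (1), then $\mathrm{id}\simeq f_1=r\theta f_1\simeq r\theta$ on $P'$, with tracks of diameter $O(\epsilon)$. This proves (2).

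Finally, choose a vertex $v$ of $M$ within $\eta$ of $x$. By $(\dagger)$, there are vertices $a_1,\dots,a_m$ over $v$ that lie in different ones of the open sets. Since $\theta(a_i)=a_i$, they lie in different components of $P'\cap B(x,\lambda)$. Choose $y_i\in Y'$ in a simplex of $N$ containing $a_i$. Each $y_i$ is within $\delta'$ of $x$, so (G1) supplies the paths required in (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-ex}]
A cube $M_0$ is $\epsilon_0$--good for any $\epsilon_0$ greater than its diameter, with the single pair $(M_0,Y_0)$ in (G2). Apply Lemma~\ref{L-step} repeatedly, with $m=i+1$ at stage $i$. This gives numbers $\lambda_i$ and $\epsilon_i$--good manifolds $M_i$. Let $c_0\ge1$ be a constant such that $c_0\epsilon$ bounds the radius, the displacements and the diameters of the tracks in that lemma. Put $\tau_i=c_0\sum_{l\ge i}\epsilon_l$. Since $\epsilon_{i+1}$ is chosen after $\lambda_i$, we can arrange that $\tau_{i+1}<\lambda_i/10$ for all $i$.

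Set
\[
X=\bigcap_iM_i,\qquad\Omega=\R^5-X=\bigcup_i\intr P_i .
\]
The composite retractions $R_{i,l}\colon M_i\to M_l$ move points at most $\tau_i$. As $l\to\infty$, they converge uniformly to a retraction $M_i\to X$. So $X$ is a retract of a cube, and hence a compact contractible ENR. Likewise, every compact subset of $\Omega$ deforms in $\Omega$ into $P_i$, rel $P_i$, with tracks of diameter at most $\tau_i$.

We claim the following.
\begin{enumerate}
\item[$(\ddagger)$] Let $\gamma$ be a path in $M_i$ from $y\in Y_i$ to $x\in X$. Then $y$ can be joined to points arbitrarily near $x$ by paths in $\Omega$ that stay within $2\tau_i$ of $\gamma$.
\end{enumerate}
For $l>i$, follow $\gamma$ until it first meets $M_l$, at a point $y_l\in Y_l$. This part of $\gamma$ lies in $\Omega$. Let $\gamma'$ be the image of the rest under $R_{i,l}$. Use (G2) for $M_l$, and start from a pair with $y_l\in U_a\cap Z_a$. Consider all pairs that can be reached from it by a chain in which consecutive sets $Z$ meet and every set $U$ meets $\gamma'$. The times at which $\gamma'$ lies in one of their sets $U$ form an open and closed set. So the union of their sets $Z$ is a path-connected subset of $\Omega$ that contains $y_l$, stays within $\epsilon_l$ of $\gamma'$, and comes within $\epsilon_l$ of $x$. Letting $l\to\infty$ proves $(\ddagger)$.

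In particular, $X$ is nowhere dense, so $\dim X\le4$. Let $V$ be an open ball meeting $X$. Alexander duality over $F$ gives isomorphisms
\[
\BM_k(X\cap V)\cong H^{5-k}(V,V\cap\Omega)\cong\widetilde H^{4-k}(V\cap\Omega),
\]
which are compatible with restriction. The stalk of $\HH_k$ at $x$ is the direct limit of these groups over the balls $V$ about $x$.

Fix such a $V$, and let $i$ be large and $j\ge1$. A $j$--cycle in $\Omega\cap B(x,\lambda_i/2)$ deforms within $\Omega\cap V$ into $P_{i+1}\cap B(x,\lambda_i)$. By Lemma~\ref{L-step}(2), it bounds in $\Omega\cap V$. Hence $\HH_k=0$ for $k\le3$.

A germ of $\HH_4$ at $x$ is represented by a locally constant function $V\cap\Omega\to F$. The germ is zero exactly when the function is constant near $x$. Consider the $i+1$ points given by Lemma~\ref{L-step}(3) at stage $i$. They lie in different components of $\Omega\cap B(x,\lambda_i/2)$, since a path between two of them would deform into $P_{i+1}\cap B(x,\lambda_i)$. By $(\ddagger)$, with $i+1$ in place of $i$, the point $x$ lies in the closure of each of these components. So the stalk at $x$ has dimension at least $i$, for every $i$. Its dimension is countable because $X$ is an ENR. It follows also that $\dim X=4$.

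It remains to check unique continuation. Let $u\colon V\cap\Omega\to F$ be locally constant, with nonzero germ at $x$. Let $\gamma$ be a path in $X\cap V$ from $x$ to a point $x'$. The maps $R_{0,i}$ are equicontinuous and fix $x$. So there is a ball $V'\subseteq V\cap M_0$ about $x$ such that $\gamma$ and all the sets $R_{0,i}(V')$ lie in one compact subset of $V$.

Given $z\in V'\cap\Omega$ and a large $i$, let $y$ be the first point of the segment $[z,x]$ that lies in $M_i$. Apply $(\ddagger)$ to the path $R_{0,i}([y,x])$ followed by $\gamma$. This shows that $x'$ lies in the closure of the component of $V\cap\Omega$ containing $z$. Since $u$ takes two different values on $V'\cap\Omega$, it takes both of them arbitrarily near $x'$. So its germ at $x'$ is nonzero. Thus $\HH_4$ has unique continuation, and $X$ is weakly arc-homogeneous by Lemma~\ref{L-path}.
\end{proof}

\end{document}
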